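\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BF}{{\mathbb{F}}}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\caL}{{\mathcal{L}}}
\newcommand{\caO}{{\mathcal{O}}}
\newcommand{\caP}{{\mathcal{P}}}
\newcommand{\fa}{{\mathfrak{a}}}
\newcommand{\fb}{{\mathfrak{b}}}
\newcommand{\fd}{{\mathfrak{d}}}
\newcommand{\ff}{{\mathfrak{f}}}
\newcommand{\fD}{{\mathfrak{D}}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\jac}{\mathrm{Jac}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ra}{\longrightarrow}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{prp}[lma]{Proposition}
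\newtheorem{qst}[lma]{Question}
\newtheorem{cor}[lma]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{rmr}[lma]{Remark}
\newtheorem{ntt}[lma]{Notation}
\newtheorem{dsc}[lma]{}

\begin{document}

\title{An asymptotic formula for the number of genus 3 zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Given a principally polarized abelian threefold over $\BF_q$ which is
geometrically the Jacobian of a plane quartic, exactly one of it and its
quadratic twist is a Jacobian over $\BF_q$. Because of this ambiguity, previous
results yield a Jacobian in only half of the isogeny classes of abelian
threefolds. We prove that the Jacobian of a smooth plane quartic occurs in all
but $O(q^{3-1/160})$ of the classes, uniformly in the characteristic $p$.
Consequently, the curves of genus 3 over $\BF_q$ have
$\frac{1024}{45}(1-\frac1p)q^3+O(q^{3-1/160})$ distinct zeta functions.
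\end{abstract}
\maketitle

%
\section{Introduction}\label{Sintro}
%
\begin{dsc}
By Tate's theorem, the zeta function of a curve over a finite field carries the
same information as the isogeny class of its Jacobian. The isogeny classes of
abelian varieties are listed by Honda--Tate theory, so to list the zeta
functions one has to decide which classes contain a Jacobian. In dimension 1
all of them do (see \cite{Wa} for the list). In dimension 2 the answer was
completed by Howe, Nart and Ritzenthaler \cite{HNR}, and the exceptional classes
have density zero. The next case is the following:
\end{dsc}
\begin{qst}\label{Qmain}
Which isogeny classes of abelian threefolds over $\BF_q$ contain the Jacobian of
a curve over $\BF_q$? Does their proportion tend to $1$ as $q\to\infty$?
\end{qst}
\begin{dsc}
Almost every class is ordinary and absolutely simple (see \cite{DH}, \cite{HZ}),
and such a class contains a principally polarized variety by a theorem of Howe
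\cite{Ho1}. By Oort and Ueno \cite{OU} this variety is geometrically a Jacobian.
However, if the curve is not hyperelliptic, then its Jacobian over $\BF_q$ may be
the quadratic twist of the given variety (see \cite{Se}), and the twist usually
lies in another isogeny class. This is {\em Serre's obstruction}. One concludes
that the proportion in Question \ref{Qmain} is at least $\frac12-o(1)$, and we
know of no better bound in the literature. The known ways of dealing with the
obstruction have the following limitations:
\begin{itemize}
  \item In odd characteristic it is computed by a value of the modular form
    $\chi_{18}$ (see \cite{LRZ}, and the algorithm in \cite{KNRR}). This decides
    one variety at a time.
  \item Complete answers are available only for thin sets of classes, such as
    the supersingular ones in characteristic 2 (see \cite{NR}).
  \item Hyperelliptic curves are unobstructed, but for odd $q$ their Jacobians
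    miss asymptotically at least a quarter of the classes (see \cite{CDF}, and
    \cite{BM} for further restrictions).
\end{itemize}
We answer the second part of Question \ref{Qmain} affirmatively, with a power
saving. Moreover, we show that in almost every class the obstruction vanishes
for asymptotically half of the principally polarized varieties. We do not
list the exceptional classes.
\end{dsc}
\begin{ntt}\label{Nmc}
Throughout, $k=\BF_q$ has characteristic $p$; the case $p=2$ is allowed.
Varieties, isogenies and automorphisms are over $k$ unless we say otherwise.
Implied constants depend at most on $\eps>0$; in particular they do not depend
on $p$. For an isogeny class $I$ of abelian threefolds denote
\[
  m(I):=\sum_{(A,\lambda)}\frac{1}{\#\aut(A,\lambda)},\qquad
  c(I):=\sum_{C}\frac{1}{\#\aut(C)}.
\]
The first sum is over the isomorphism classes of principally polarized
varieties with $A\in I$. The second is over the isomorphism classes of smooth
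plane quartics with $\jac(C)\in I$. Since a general quartic has one automorphism
and its Jacobian has two, the relation $c(I)\approx m(I)$ says that about half
of the $(A,\lambda)$ are Jacobians.
\end{ntt}
\begin{thm}\label{Tmain}
For $0<\eta\leq1$, the number of isogeny classes $I$ of abelian threefolds over
$\BF_q$ such that
\[
  |c(I)-m(I)|\geq\eta\, m(I)
\]
is $O(\eta^{-2/3}q^{3-1/160})$. In particular (take $\eta=1$), all but
$O(q^{3-1/160})$ classes contain the Jacobian of a smooth plane quartic over
$\BF_q$.
\end{thm}
\begin{cor}\label{Czeta}
The number of distinct zeta functions of smooth projective geometrically
connected curves of genus $3$ over $\BF_q$ is
\[
  \frac{1024}{45}\Bigl(1-\frac1p\Bigr)q^3+O(q^{3-1/160}).
\]
\end{cor}
\begin{dsc}\label{Ddiagram}
An isogeny class has about $q^3$ members, in a moduli space with about $q^6$
points, so it is too sparse for a direct character sum estimate. Instead we
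compare the obstructions of two quotients of the same threefold, using the
diagram
\[
  \xymatrix{
  & & Z_3 \ar[dl] \ar[dr] \\
  & Z_1 \ar[dl] \ar[dr] & & Z_2 \ar[dl] \ar[dr] \\
  U \ar[dr]_{t} & & W \ar[dl]_{v} \ar[d]^{u} \ar[dr]^{v'} & & U \ar[dl]^{t} \\
  & X & X & X
  }
\]
in which:
\begin{itemize}
  \item $X$ and $U$ are the moduli spaces of principally polarized threefolds
    and of plane quartics (with a level structure), and $t$ is the Torelli map.
  \item A point of $W$ is a threefold $A$ with maximal isotropic subgroups
    $G\subset A[\ell]$ and $G'\subset A[\ell']$, for two small primes
    $\ell\neq\ell'$.
  \item The maps $u,v,v'$ send this point to $A,A/G,A/G'$ respectively.
  \item The three squares are cartesian.
\end{itemize}
We show that $Z_3$ is geometrically irreducible, so the obstructions of $A/G$ and
$A/G'$ are uncorrelated. As both quotients lie in the class of $A$, averaging
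over $\ell$ and $\ell'$ gives cancellation inside almost every class.

The averaging step is an analogue, for Hecke correspondences, of K\'atai's
orthogonality criterion for multiplicative functions (see \cite{Ka},
\cite{BSZ}). The idea of separating Hecke translates of the Torelli double cover
by their branch divisors appears, over the complex numbers, in Nori's work on
the Griffiths group \cite{No}. Estimating $m(I)$ by relative class numbers
follows Howe \cite{Ho2}.

In section \ref{Sback} we collect the results that we quote. In section
\ref{Scon} we construct the diagram, and deduce from a point count on it a mean
square estimate for $c(I)-m(I)$. The point count is proved in section \ref{SZ}.
In section \ref{Sm} we show that $m(I)$ is rarely small, and prove Theorem
\ref{Tmain} and Corollary \ref{Czeta}.
\end{dsc}
%
\section{Technical Background}\label{Sback}
%
\begin{ntt}\label{NX}
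Put $n=3$ if $p\neq3$, and $n=4$ if $p=3$. Let $E$ be a finite \'etale group
scheme over $k$, geometrically isomorphic to $(\BZ/n\BZ)^6$, with a perfect
alternating pairing into $\mu_n$. There are $O(1)$ such $E$ up to isomorphism.

Denote by $X=X_E$ the fine moduli space over $k$ of principally polarized
abelian threefolds $A$ with a symplectic isomorphism $\alpha:A[n]\to E$. Denote
by $M=M_E$ the fine moduli space of smooth curves $C$ of genus 3 with a
symplectic isomorphism $\alpha:\jac(C)[n]\to E$. Let $t:M\to X$ be the Torelli
map, and let $U=U_E\subset M$ be the open set of non-hyperelliptic curves, that
is, of plane quartics. Denote by $\omega$ the determinant of the Hodge bundle,
both on $X$ and on $M$.
\end{ntt}
\begin{thm}[see \cite{FC} IV.5 and V.2]\label{TFC}
The variety $X$ is smooth and geometrically irreducible of dimension $6$.
Moreover:
\begin{enumerate}
  \item\label{Imono} For every $N$ prime to $pn$, the geometric monodromy group
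    of the $N$-torsion of the universal family is $\Sp_6(\BZ/N\BZ)$.
  \item\label{Istar} There is a normal projective variety $X^*\supset X$ (the
    minimal compactification, normalized if necessary) with
    $\dim(X^*\smallsetminus X)=3$. For an absolute constant $r$, the bundle
    $\omega^r$ extends to an ample and globally generated line bundle on $X^*$,
    of degree $O(1)$.
\end{enumerate}
\end{thm}
\begin{thm}[see \cite{OU}, \cite{OS}, \cite{Se}]\label{Ttorelli}
The variety $M$ is smooth of dimension $6$. The image of $t$ is the open set
$X^\circ$ of geometrically indecomposable points, and
$\dim(X\smallsetminus X^\circ)=4$. The map $t:M\to X^\circ$ is finite and flat of
degree $2$, with geometric fibers $\{(C,\alpha),(C,-\alpha)\}$. It is \'etale on
$U$. The fiber is a single point exactly over the hyperelliptic locus
$H\subset X^\circ$, which is closed in $X^\circ$ and of pure dimension $5$.
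\end{thm}
\begin{thm}\label{TLW}
The following bounds hold:
\begin{enumerate}
  \item\label{Itriv} {\rm(see \cite{LR})} A closed subset of $\BP^N_{\ol{k}}$
    whose components have dimension at most $d$ and total degree at most $\Delta$
    contains at most $2\Delta q^d$ points of $\BP^N(k)$.
  \item\label{ICM} {\rm(\cite{CM} Theorem 7.1)} If $V$ is a geometrically
    irreducible affine variety over $k$ of dimension $d>0$ and degree $\Delta$,
    and $q>2(d+1)\Delta^2$, then
    \[
      |\#V(k)-q^d|\leq(\Delta-1)(\Delta-2)q^{d-1/2}+5\Delta^{13/3}q^{d-1}.
    \]
\end{enumerate}
\end{thm}
\begin{rmr}\label{Runif}
Over $\ol{k}$ the spaces of Notation \ref{NX} are fibers of fixed schemes of
finite type over $\BZ[1/n,\zeta_n]$. The choice of $E$ only twists them by a
finite group, which acts also on the compactification and on $\omega$. This has
two consequences. First, $t$ is quasi-finite, so $\omega$ is ample on both
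schemes, and we may choose $r$ so that the sections of $\omega^r$ define
immersions of $X$ and of $M$ into projective spaces. Second, the closed set
$X^*\smallsetminus t(U)$ has dimension $5$ and degree $O(1)$, so it has $O(q^5)$
points over $k$.
\end{rmr}
\begin{thm}[Chai \cite{Ch}]\label{TChai}
Let $(A,\lambda)$ be an ordinary principally polarized abelian variety over
$\ol{k}$, and let $\ell\neq p$ be a prime. The principally polarized varieties
$(B,\mu)$ admitting an isogeny $\phi:A\to B$ with $\phi^*\mu=\ell^s\lambda$ for
some $s\geq0$ are Zariski dense in the moduli space.
\end{thm}
\begin{rmr}\label{Rord}
The locus $H$ contains an ordinary point over $\ol{k}$. For odd $p$ see
\cite{GP}. For $p=2$ take the curve $y^2+y=x+\sum_{i=1}^3(x-a_i)^{-1}$ with
distinct $a_i$; it is ordinary by the Deuring--Shafarevich formula.
\end{rmr}
\begin{thm}[DiPippo and Howe \cite{DH}]\label{TDH}
The number of isogeny classes of $g$-dimensional abelian varieties over $k$ is
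$O(q^{g(g+1)/4})$ for $g\leq3$. For $g=3$ it is
\[
  \frac{1024}{45}\Bigl(1-\frac1p\Bigr)q^3+O(q^{5/2}),
\]
and $O(q^{5/2})$ of these classes are not ordinary.
\end{thm}
\begin{thm}[Deligne \cite{De}, Howe \cite{Ho1}]\label{THowe}
Let $I$ be a simple ordinary isogeny class. Its Weil polynomial is irreducible,
and the Frobenius $\pi$ generates a CM field $K$. Let $\fd$ be the different of
$K$. There is a CM type $\Phi$ of $K$ for which the following sets are in
bijection:
\begin{itemize}
  \item Principally polarized varieties in $I$ with endomorphism ring $\caO_K$,
    up to isomorphism.
  \item Pairs of a fractional ideal $\fa$ and a totally imaginary $\xi\in K$,
    with $\xi\fa\ol{\fa}\fd=\caO_K$ and $\mathrm{Im}\,\varphi(\xi)>0$ for all
    $\varphi\in\Phi$, up to
    $(\fa,\xi)\sim(\gamma\fa,\xi/(\gamma\ol{\gamma}))$ for $\gamma\in K^\times$.
\end{itemize}
The automorphisms of such a polarized variety are the roots of unity in $K$.
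\end{thm}
%
\section{The construction}\label{Scon}
%
\begin{ntt}\label{NY}
Fix $E$, and fix a real number $L$ with $2\leq L\leq q^{1/53}$. Denote by $\caP$
the set of primes $\ell\leq L$ with $\ell\neq p$ and $\ell\equiv1\pmod n$, and
put $P:=\#\caP$. Once $L$ exceeds an absolute constant we have $P\gg L/\log L$.

For $\ell\in\caP$ let $u:Y_\ell\to X$ be the finite \'etale cover parametrizing
the maximal isotropic subgroups $G\subset A[\ell]$. Its degree is
$(\ell+1)(\ell^2+1)(\ell^3+1)$. Let $\phi:A\to A/G$ be the quotient map. The
variety $A/G$ has a unique principal polarization $\lambda'$ with
$\phi^*\lambda'=\ell\lambda$. As $\ell\equiv1\pmod n$, the map $\phi$ is a
symplectic isomorphism on the $n$-torsion. Thus we get a second map
\[
  v:Y_\ell\ra X,\qquad (A,\alpha,G)\mapsto(A/G,\alpha\circ\phi^{-1}).
\]
\end{ntt}
\begin{lma}\label{Lsym}
The following properties hold:
\begin{enumerate}
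  \item There is an involution of $Y_\ell$, defined over $k$, which interchanges
    $u$ and $v$. In particular $v$ is finite \'etale of the same degree as $u$.
  \item The line bundles $v^*\omega$ and $u^*\omega$ are isomorphic.
\end{enumerate}
\end{lma}
\begin{proof}
The involution sends $(A,\alpha,G)$ to $(A/G,\alpha\circ\phi^{-1},A[\ell]/G)$.
Indeed, the composition of the two quotient maps is multiplication by $\ell$,
which is the identity on $A[n]$. The isomorphism in the second claim is the
pullback of invariant 3-forms by the separable isogeny $\phi$.
\end{proof}
\begin{ntt}\label{NW}
For $\ell,\ell'\in\caP$ consider the fiber product $Y_\ell\times_XY_{\ell'}$ with
respect to the maps $u$. We use Theorem \ref{TFC}(\ref{Imono}) and Witt's theorem
to find its components. If $\ell\neq\ell'$ it is geometrically irreducible. If
$\ell=\ell'$ it is a disjoint union of four geometrically irreducible varieties
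over $k$, indexed by $\dim(G\cap G')$, and one of them is $Y_\ell$.

Denote by $W$ any one of these varieties, and by $u,v,v':W\to X$ the maps given
by $A,A/G,A/G'$. They are finite \'etale of degree $O(L^{12})$. If
$\ell\neq\ell'$ denote also
\[
  Z_1:=W\times_{v,X,t}U,\qquad Z_2:=W\times_{v',X,t}U,\qquad
  Z_3:=Z_1\times_WZ_2.
\]
\end{ntt}
The following proposition is proved in section \ref{SZ}.
\begin{prp}\label{Pcount}
If $Z$ is any of the varieties $X,W,Z_1,Z_2,Z_3$, then
\[
  \#Z(k)=q^6+O(q^6/L).
\]
\end{prp}
\begin{dfn}\label{DT}
For $x\in X(k)$ let $j(x)$ be the number of points of $U(k)$ above $x$, and put
$\chi(x):=j(x)-1$. Thus $\chi(x)=1$ if $x$ is the Jacobian of a smooth plane
quartic over $k$, and $\chi(x)=-1$ otherwise. On real functions on $X(k)$ we use
the inner product $\langle\psi,\psi'\rangle=\sum_x\psi(x)\psi'(x)$, and the
operators
\[
  T_\ell\psi(x):=\sum_{y\in Y_\ell(k),\ u(y)=x}\psi(v(y)),\qquad
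  T:=\sum_{\ell\in\caP}T_\ell.
\]
By Lemma \ref{Lsym} these operators are self-adjoint.
\end{dfn}
\begin{lma}\label{Lvar}
We have $\|T\chi\|^2+\|T1-P\|^2\ll Pq^6$.
\end{lma}
\begin{proof}
By definition,
\[
  \langle T_\ell\psi,T_{\ell'}\psi'\rangle=
  \sum_{w\in(Y_\ell\times_XY_{\ell'})(k)}\psi(v(w))\,\psi'(v'(w)).
\]
Hence for $\ell\neq\ell'$ we have
\[
  \begin{aligned}
  \langle T_\ell\chi,T_{\ell'}\chi\rangle
    &=\#Z_3(k)-\#Z_2(k)-\#Z_1(k)+\#W(k),\\
  \langle T_\ell1-1,T_{\ell'}1-1\rangle
    &=\#W(k)-\#Y_\ell(k)-\#Y_{\ell'}(k)+\#X(k).
  \end{aligned}
\]
Both are $O(q^6/L)$ by Proposition \ref{Pcount}. For $\ell=\ell'$ the same
proposition gives
\[
  \|T_\ell\chi\|^2\leq\|T_\ell1\|^2=\#(Y_\ell\times_XY_\ell)(k)\ll q^6,
\]
and therefore also $\|T_\ell1-1\|^2\ll q^6$. Summing over $\ell$ and $\ell'$
gives the bound $O(Pq^6+P^2q^6/L)$, and $P\leq L$.
\end{proof}
\begin{thm}\label{Tvar}
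The following estimates hold:
\begin{enumerate}
  \item\label{Ims} Summing over the isogeny classes with $m(I)>0$,
  \[
    \sum_I\frac{(c(I)-m(I))^2}{m(I)}\ll q^{6-1/53}\log q.
  \]
  \item\label{Ismall} Let $2\leq L\leq q^{1/53}$. Consider the principally
    polarized threefolds $A$ over $k$ such that, for every prime $\ell\leq L$, no
    quotient of $A$ by a $k$-rational maximal isotropic subgroup of $A[\ell]$ is
    the Jacobian of a smooth plane quartic over $k$. Their number, weighted by
    $1/\#\aut$, is $O(q^6\log L/L)$.
\end{enumerate}
\end{thm}
\begin{proof}
For an isogeny class $I$ let $e_I$ be the indicator function of the points of
$X_E(k)$ whose abelian variety lies in $I$. Put
\[
  N_E(I):=\langle1,e_I\rangle,\qquad S_E(I):=\langle\chi,e_I\rangle,\qquad
  w_E:=1/\#\aut(E).
\]
A principally polarized variety, or a curve, determines $E$ up to isomorphism.
It then has $\#\aut(E)$ level structures, on which its automorphism group acts
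freely since $n\geq3$. Therefore
\begin{equation}\label{Emass}
  m(I)=\sum_Ew_EN_E(I),\qquad c(I)-m(I)=\sum_Ew_ES_E(I).
\end{equation}
In particular $|c(I)-m(I)|\leq m(I)$ and $\sum_Im(I)\ll q^6$. So the first claim
is trivial for bounded $q$, and the second is trivial for bounded $L$. We may
thus assume that $P\gg L/\log L$, where for the first claim we take $L=q^{1/53}$.

The points $u(y)$ and $v(y)$ are isogenous over $k$ for every $y\in Y_\ell(k)$,
so $Te_I=e_I\cdot T1$. As $T$ is self-adjoint,
$\langle T\chi,e_I\rangle=\langle\chi\cdot T1,e_I\rangle$. This can be written as
\[
  P\,S_E(I)=\langle\psi,e_I\rangle,\qquad\text{where }
  \psi:=T\chi+(P-T1)\chi.
\]
The functions $e_I$ are orthogonal, and $\|e_I\|^2=N_E(I)$. By Bessel's
inequality and Lemma \ref{Lvar},
\[
  \sum_{I:\,N_E(I)>0}\frac{S_E(I)^2}{N_E(I)}\leq\frac{\|\psi\|^2}{P^2}
  \ll\frac{q^6}{P}.
\]
By \eqref{Emass} and the Cauchy--Schwarz inequality,
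\[
  \frac{(c(I)-m(I))^2}{m(I)}\leq\sum_{E:\,N_E(I)>0}w_E\frac{S_E(I)^2}{N_E(I)}.
\]
Summing over $I$ and over the $O(1)$ choices of $E$ proves the first claim.

If $x\in X_E(k)$ is as in the second claim, then $Tj(x)=0$, that is,
\[
  T\chi(x)+(T1(x)-P)=-P.
\]
By Lemma \ref{Lvar} there are $O(q^6/P)$ such points. Now sum over $E$ with the
weights $w_E$.
\end{proof}
%
\section{Analysis of $W$ and $Z_1,Z_2,Z_3$}\label{SZ}
%
\begin{ntt}
We keep Notation \ref{NW}. Denote
\[
  W^\circ:=v^{-1}(X^\circ)\cap{v'}^{-1}(X^\circ).
\]
Its complement in $W$ has dimension 4. Denote by $\ol{H}$ the closure of $H$ in
$X$. For a subset $S\subset X(\ol{k})$ put $\tau_\ell S:=v(u^{-1}(S))$, where
$u,v$ are the two maps from $Y_\ell$. If $S$ is closed, then $\tau_\ell S$ is
closed of the same dimension. By Lemma \ref{Lsym} we have
$x'\in\tau_\ell\{x\}$ if and only if $x\in\tau_\ell\{x'\}$. In particular
$S\subset\tau_\ell\tau_\ell S$.
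\end{ntt}
\begin{lma}\label{Lbranch}
If $\ell\neq\ell'$, then $v^{-1}(\ol{H})\neq{v'}^{-1}(\ol{H})$ in $W(\ol{k})$.
\end{lma}
\begin{proof}
Assume that the two sets are equal. This means that
\[
  \tau_{\ell'}\tau_\ell\ol{H}\subset\ol{H},\qquad
  \tau_\ell\tau_{\ell'}\ol{H}\subset\ol{H}.
\]
Hence
\[
  \tau_\ell\tau_\ell\ol{H}\subset
  \tau_\ell\tau_{\ell'}\tau_{\ell'}\tau_\ell\ol{H}\subset\ol{H}.
\]
So $S:=\ol{H}\cup\tau_\ell\ol{H}$ is closed of dimension 5, and
$\tau_\ell S\subset S$. By Remark \ref{Rord} it contains an ordinary point
$(A,\lambda,\alpha)$.

Let $\phi:A\to B$ be an isogeny as in Theorem \ref{TChai}, with $s\geq1$. By the
symplectic elementary divisor theorem there is a symplectic basis of
$A[\ell^s]$ in which
\[
  \ker\phi=\bigoplus_{i=1}^3
  \bigl(\BZ/\ell^{a_i}\BZ\oplus\BZ/\ell^{s-a_i}\BZ\bigr),\qquad a_i\geq s/2.
\]
Each $a_i$ is positive, so $\ker\phi$ contains a maximal isotropic subgroup $G$
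of $A[\ell]$. The induced isogeny $A/G\to B$ is of the same type, with $s-1$ in
place of $s$. By induction, $(B,\mu)$ with some level structure lies in $S$. By
Theorem \ref{TChai} the set $S$ has dimension 6, which is a contradiction.
\end{proof}
\begin{prp}\label{Pirr}
The varieties $Z_1,Z_2,Z_3$ are smooth and geometrically irreducible.
\end{prp}
\begin{proof}
We work over $\ol{k}$. The three varieties are \'etale over $W$. So they are
smooth, and each of their components dominates $W$. Consider
\[
  D:=W^\circ\times_{v,X,t}M,\qquad D':=W^\circ\times_{v',X,t}M.
\]
These varieties are \'etale over $M$, hence smooth. They are finite and flat of
degree 2 over $W^\circ$. The fibers consist of a single point exactly over
\[
  R:=v^{-1}(H)\cap W^\circ,\qquad R':={v'}^{-1}(H)\cap W^\circ
\]
respectively. The set $v^{-1}(\ol{H})$ has pure dimension 5, and
$\dim(W\smallsetminus W^\circ)=4$. So $R$ is dense in $v^{-1}(\ol{H})$, and
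likewise $R'$ is dense in ${v'}^{-1}(\ol{H})$. Thus $R$ and $R'$ are not empty,
and by Lemma \ref{Lbranch} they are different.

If $D$ were reducible, it would be a disjoint union of two copies of $W^\circ$,
and $R$ would be empty. So $D$ is irreducible, and it is the normalization of
$W^\circ$ in a separable quadratic extension of $\ol{k}(W)$. The same holds for
$D'$. The two extensions are not isomorphic, since $R\neq R'$. Hence their tensor
product over $\ol{k}(W)$ is a field. The spectra of these three fields are the
generic fibers of $Z_1,Z_2,Z_3$ over $W$.
\end{proof}
\begin{lma}\label{Lbir}
The map $(u,v,v'):W\to X\times X\times X$ is birational onto its image.
\end{lma}
\begin{proof}
The map $u$ is \'etale. So it suffices to show that $(v,v')$ separates the points
of $W$ above the geometric generic point $A$ of $X$. An endomorphism of $A$ is
defined over a finite extension of $\ol{k}(X)$. By Theorem
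\ref{TFC}(\ref{Imono}) its action on the $\ell$-adic Tate module commutes with an
open subgroup of $\Sp_6(\BZ_\ell)$, hence is scalar. Thus $\End(A)=\BZ$. An
isomorphism $A/G_1\cong A/G_2$, for two maximal isotropic subgroups of
$A[\ell]$, gives an element of $\End(A)\otimes\BQ=\BQ$ of degree 1. This element
is $\pm1$, so $G_1=G_2$. The same applies to $\ell'$.
\end{proof}
\begin{lma}\label{LLW}
Let $Z^*$ be a geometrically irreducible projective variety of dimension $6$ over
$k$. Let $\caL$ be an ample and globally generated line bundle on $Z^*$, whose
sections define a map which is birational onto its image. Put
$\Delta:=(\caL^6)$. Then
\[
  \#Z^*(k)=q^6+O(\Delta^2q^{11/2}+\Delta^{13/3}q^5).
\]
\end{lma}
\begin{proof}
The sections define a finite birational map $\rho:Z^*\to V\subset\BP^N$, and $V$
has degree $\Delta$. We first claim that the stated estimate holds for $\#V(k)$.
The section of $V$ by a coordinate hyperplane has $O(\Delta q^5)$ points, by
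Theorem \ref{TLW}(\ref{Itriv}). If $q>14\Delta^2$ we apply Theorem
\ref{TLW}(\ref{ICM}) to the complement of this section. If $q\leq14\Delta^2$,
then $\Delta q^6\ll\Delta^2q^{11/2}$, and the claim follows from Theorem
\ref{TLW}(\ref{Itriv}).

Over $\ol{k}$, a general linear projection maps $V$ finitely and birationally
onto a hypersurface of degree $\Delta$ in $\BP^7$. A nonzero partial derivative
of its equation cuts out on $V$ a closed set $V_0$, of dimension at most 5 and of
degree at most $\Delta^2$. A finite birational map of varieties is an
isomorphism over the smooth locus of its target. Hence $\rho$ is an isomorphism
over $V\smallsetminus V_0$, and each $k$-point outside $V_0$ has exactly one
preimage in $Z^*(k)$. The set $V_0$ contains $O(\Delta^2q^5)$ points over $k$.
Each fiber of $\rho$ has at most $\Delta$ points, since a further projection
gives a finite map of degree $\Delta$ from $Z^*$ to the normal variety $\BP^6$.
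Therefore $\#Z^*(k)-\#V(k)=O(\Delta^3q^5)$.
\end{proof}
\begin{proof}[Proof of Proposition \ref{Pcount}]
For $Z=X$, apply Lemma \ref{LLW} to $X^*$ and $\omega^r$, and use Remark
\ref{Runif}. This gives $\#X(k)=q^6+O(q^{11/2})$.

Let $Z$ be one of $W,Z_1,Z_2,Z_3$. It is smooth and geometrically irreducible, by
Notation \ref{NW} and Proposition \ref{Pirr}. It is \'etale over $X$ by way of
$u$, of generic degree $O(L^{12})$. Let $u^*:Z^*\to X^*$ be the normalization of
$X^*$ in $k(Z)$. By Zariski's main theorem $Z$ is open in $Z^*$. Let $\caL$ be the
pullback of $\omega^{3r}$ to $Z^*$. It is ample and globally generated, and
\[
  \Delta:=(\caL^6)\ll L^{12}.
\]

We check that the sections of $\caL$ define a birational map. The part of $Z^*$
above $X$ is finite over $W$. Let $Z^\circ\subset Z^*$ be the preimage of
$W^\circ$. Its complement in $Z^*$ has codimension at least 2. Each projection
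$Z\to U$ that occurs in the definition of $Z$ extends from $Z\cap Z^\circ$ to a
morphism $Z^\circ\to M$, since $Z^\circ$ is normal and $M$ is finite over
$X^\circ$. Define three morphisms on $Z^\circ$:
\begin{itemize}
  \item $g_1$ is the map to $X$ given by $u$.
  \item $g_2$ is the lift of $v$ to $M$ if $Z=Z_1$ or $Z_3$, and is $v$
    otherwise.
  \item $g_3$ is the lift of $v'$ to $M$ if $Z=Z_2$ or $Z_3$, and is $v'$
    otherwise.
\end{itemize}
By Lemma \ref{Lbir} and the definition of $Z$ as a fiber product, the map
$(g_1,g_2,g_3)$ is birational onto its image. By Lemma \ref{Lsym} the three line
bundles $g_i^*\omega$ are isomorphic. So if $s_1,s_2,s_3$ are sections of
$\omega^r$ on the targets of $g_1,g_2,g_3$, then
$g_1^*s_1\cdot g_2^*s_2\cdot g_3^*s_3$ is a section of $\caL$ on $Z^\circ$. It
extends to $Z^*$, because $Z^*$ is normal. By Remark \ref{Runif}, suitable
products of this form define the composition of $(g_1,g_2,g_3)$ with an immersion
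and a Segre embedding. Hence the sections of $\caL$ define a birational map, and
Lemma \ref{LLW} gives
\[
  \#Z^*(k)=q^6+O(L^{24}q^{11/2}+L^{52}q^5).
\]

It remains to count the $k$-points of $Z^*\smallsetminus Z$. Over
$v^{-1}(t(U))\cap{v'}^{-1}(t(U))$ the map $Z\to W$ is finite, so there $Z=Z^*$.
A point of $Z^*\smallsetminus Z$ therefore lies above $X^*\smallsetminus X$, or
above a point $w\in W$ with $v(w)\notin t(U)$ or $v'(w)\notin t(U)$. The maps
$u^*,v,v'$ have degree $O(L^{12})$, and $Z^*$ has degree at most 4 over $W$. By
Remark \ref{Runif} there are $O(L^{12}q^5)$ such $k$-points. Since
$L\leq q^{1/53}$, all three error terms are $O(q^6/L)$.
\end{proof}
%
\section{Analysis of $m(I)$}\label{Sm}
%
\begin{ntt}\label{NK}
Let $I$ be a simple ordinary class of threefolds, with Frobenius $\pi$. Denote
\[
  K:=\BQ(\pi),\qquad\beta:=\pi+q/\pi,\qquad F:=\BQ(\beta).
\]
Then $K$ is a sextic CM field, and $F$ is its real cubic subfield. The class $I$
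is determined by the minimal polynomial
\[
  h(x)=x^3+b_1x^2+b_2x+b_3\in\BZ[x]
\]
of $\beta$. The roots of $h$ lie in $(-2\sqrt{q},2\sqrt{q})$, so
$b_i\ll q^{i/2}$. Denote by $d_K,d_F$ the absolute values of the discriminants of
$K,F$, and by $\fD\subset\caO_F$ the relative discriminant of $K/F$. Thus
$d_K=d_F^2\,\Nm\fD$.
\end{ntt}
\begin{lma}\label{Lclass}
We have $m(I)\gg q^{-\eps}(d_F\,\Nm\fD)^{1/2}$.
\end{lma}
\begin{proof}
The extension $K/F$ is ramified at a finite prime. Otherwise $-1$ would be a
local norm at all the finite places of $F$ and at none of its three real places,
contradicting Hilbert reciprocity. By class field theory, the norm map from
$\Cl(K)$ to the narrow class group $\Cl^+(F)$ is then surjective. Each of its
fibers has at least $h_K/(8h_F)$ elements, where $h_K,h_F$ are the class numbers.

In the notation of Theorem \ref{THowe}, choose a totally imaginary $\xi_0$ with
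$\mathrm{Im}\,\varphi(\xi_0)>0$ for all $\varphi\in\Phi$. The relative different
of $K/F$ is generated by the totally imaginary elements $x-\ol{x}$, for
$x\in\caO_K$. Hence $\xi_0\fd=\fb\caO_K$ for a fractional ideal $\fb$ of $F$. If
the norm of $\fa$ lies in the narrow class of $\fb^{-1}$, then
$\xi_0\fa\ol{\fa}\fd=\delta\caO_K$ for a totally positive $\delta\in F$, and
$(\fa,\xi_0/\delta)$ is a pair as in Theorem \ref{THowe}. Different ideal classes
give inequivalent pairs, and $K$ has at most 18 roots of unity. Therefore
$m(I)\gg h_K/h_F$.

The regulators satisfy $R_K\leq4R_F$. The Brauer--Siegel theorem for fields of
fixed degree (see \cite{Br}) gives
\[
  h_KR_K\gg d_K^{1/2-\eps},\qquad h_FR_F\ll d_F^{1/2+\eps}.
\]
Since $d_K$ is bounded by a fixed power of $q$, we get
$h_K/h_F\gg q^{-\eps}(d_K/d_F)^{1/2}$ for every $\eps>0$.
\end{proof}
\begin{lma}\label{Lsieve}
Let $Q\geq2$ and $J\geq1$, and let $a$ be an integer with $0<|a|\leq Q^2$. The
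number of integers $y$ with $|y|\leq Q$ such that
\[
  y^2-a=dz^2\quad\text{for some integers }z\geq1,\ 0<|d|\leq J
\]
is $O\bigl(Q^\eps(J^{1/2}+Q^{2/3})\bigr)$.
\end{lma}
\begin{proof}
Note that $|d|z^2\leq2Q^2$. If $z>Q^{2/3}$, then $|d|\leq2Q^{2/3}$. For each
$d\neq0$ the equation $y^2-dz^2=a$ has $O(Q^\eps)$ solutions with $|y|,z\leq2Q$
(see \cite{VW} Lemma 3.5). So this range contributes $O(Q^{2/3+\eps})$.

Now fix $z\leq Q^{2/3}$, and let $s$ be the largest integer with $s\mid z$ and
$s^2\mid a$. We count the solutions of $y^2\equiv a\pmod{z^2}$ one prime at a
time. Let $\ell^e$ be the exact power of a prime $\ell$ dividing $z$, and let
$\ell^f$ be the exact power dividing $a$. The number of solutions modulo
$\ell^{2e}$ is $\ell^e$ if $f\geq2e$. If $f<2e$, it is at most $4\ell^{f/2}$ for
even $f$, and zero for odd $f$. Hence there are $O(Q^\eps s)$ solutions modulo
$z^2$.

The inequality $|y^2-a|\leq Jz^2$ confines $|y|$ to an interval of length at most
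$(2J)^{1/2}z$. So $z$ contributes $O\bigl(Q^\eps s(J^{1/2}/z+1)\bigr)$ values of
$y$. Writing $z=sz'$, the total contribution of this range is
\[
  \ll Q^\eps\sum_{s^2\mid a}\ \sum_{z'\leq Q^{2/3}/s}
  \Bigl(\frac{J^{1/2}}{z'}+s\Bigr)\ll Q^{3\eps}(J^{1/2}+Q^{2/3}).
  \qedhere
\]
\end{proof}
\begin{prp}\label{Pmass}
For $B\geq1$, the number of isogeny classes of abelian threefolds with
$m(I)\leq q^3/B$ is
\[
  O\bigl(q^{3+\eps}B^{-1/2}+q^{5/2+\eps}\bigr).
\]
\end{prp}
\begin{proof}
By Theorem \ref{TDH} there are $O(q^{5/2})$ classes which are not ordinary. A
class which is not simple contains the product of an elliptic curve and a
surface, so there are $O(q^2)$ such classes. We may therefore assume that $I$ is
as in Notation \ref{NK}. By Lemma \ref{Lclass}, if $m(I)\leq q^3/B$, then
\[
  \min(d_F,\Nm\fD)\leq J,\qquad\text{where }J\ll q^{3+\eps}/B.
\]
If $J<1$ there are no such classes, so assume that $J\geq1$.

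We have $\disc(h)=d_Fz_1^2$, where $z_1$ is the index of $\BZ[\beta]$ in
$\caO_F$. The order $\caO_F[\pi]$ has relative discriminant
$(\beta^2-4q)\caO_F=\fD\ff^2$ for an integral ideal $\ff$; put $z_2:=\Nm\ff$. The
norm of $\beta^2-4q$ is negative, and equals $h(2\sqrt{q})h(-2\sqrt{q})$.
Expanding $\disc(h)$ and this norm gives
\[
  \begin{aligned}
  (27b_3+2b_1^3-9b_1b_2)^2-4(b_1^2-3b_2)^3&=-27\,d_F\,z_1^2,\\
  (b_3+4qb_1)^2-4q(b_2+4q)^2&=-\Nm\fD\cdot z_2^2.
  \end{aligned}
\]
Fix $b_1$ and $b_2$. Each left hand side has the form $y^2-a$, where $a\ll q^3$
is fixed, and $y\ll q^{3/2}$ determines $b_3$. In both cases $a\neq0$, because
the right hand side is negative. By Lemma \ref{Lsieve}, with $Q$ a constant
multiple of $q^{3/2}$, there are $O\bigl(q^\eps(J^{1/2}+q)\bigr)$ values of $b_3$
for which $\min(d_F,\Nm\fD)\leq J$. There are $O(q^{3/2})$ pairs $(b_1,b_2)$, and
the claim follows.
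\end{proof}
\begin{proof}[Proof of Theorem \ref{Tmain}]
Put $B:=(\eta^2q^{1/53})^{2/3}$. If $B<1$, then $\eta^{-2/3}>q^{1/159}$, and the
claim follows from Theorem \ref{TDH}. Assume that $B\geq1$. A class with
$m(I)>q^3/B$ and $|c(I)-m(I)|\geq\eta\,m(I)$ contributes at least $\eta^2q^3/B$
to the sum in Theorem \ref{Tvar}(\ref{Ims}). So the number of these classes is
\[
  \ll\eta^{-2}B\,q^{3-1/53}\log q=\eta^{-2/3}q^{3-1/159}\log q.
\]
By Proposition \ref{Pmass}, the number of classes with $m(I)\leq q^3/B$
(including those with $m(I)=0$) is
\[
  \ll\eta^{-2/3}q^{3-1/159+\eps}+q^{5/2+\eps}.
\]
Taking $\eps=\frac1{159}-\frac1{160}$ proves the first assertion. A class which
contains no Jacobian of a smooth plane quartic has $c(I)=0$, so it is counted
when $\eta=1$.
\end{proof}
\begin{proof}[Proof of Corollary \ref{Czeta}]
Two curves have the same zeta function if and only if their Jacobians are
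isogenous. Now combine Theorem \ref{Tmain} with Theorem \ref{TDH}.
\end{proof}
\begin{rmr}
We have not tried to optimize the exponents. The constant in Theorem
\ref{Tmain} is not effective, because Lemma \ref{Lclass} uses the Brauer--Siegel
theorem. Theorem \ref{Tvar} does not depend on that lemma.
\end{rmr}

\begin{thebibliography}{KNRR}
\bibitem[BM]{BM} M. Borodin, L. May, {\em Hyperelliptic Jacobians in isogeny
classes of abelian threefolds over finite fields}, arXiv:2508.16885.
\bibitem[Br]{Br} R. Brauer, {\em On the zeta-functions of algebraic number
fields}, Amer. J. Math. 69 (1947), 243--250.
\bibitem[BSZ]{BSZ} J. Bourgain, P. Sarnak, T. Ziegler, {\em Disjointness of
Moebius from horocycle flows}, in: From Fourier analysis and number theory to
Radon transforms and geometry, Springer, 2013, 67--83.
\bibitem[CDF]{CDF} E. Costa, R. Donepudi, R. Fernando, V. Karemaker,
C. Springer, M. West, {\em Restrictions on Weil polynomials of Jacobians of
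hyperelliptic curves}, arXiv:2002.02067.
\bibitem[Ch]{Ch} C.-L. Chai, {\em Every ordinary symplectic isogeny class in
positive characteristic is dense in the moduli}, Invent. Math. 121 (1995),
439--479.
\bibitem[CM]{CM} A. Cafure, G. Matera, {\em Improved explicit estimates on the
number of solutions of equations over a finite field}, Finite Fields Appl. 12
(2006), 155--185.
\bibitem[De]{De} P. Deligne, {\em Vari\'et\'es ab\'eliennes ordinaires sur un
corps fini}, Invent. Math. 8 (1969), 238--243.
\bibitem[DH]{DH} S. DiPippo, E. Howe, {\em Real polynomials with all roots on the
unit circle and abelian varieties over finite fields}, J. Number Theory 73
(1998), 426--450; corrigendum, 83 (2000), 182.
\bibitem[FC]{FC} G. Faltings, C.-L. Chai, {\em Degeneration of abelian
varieties}, Springer, 1990.
\bibitem[GP]{GP} D. Glass, R. Pries, {\em Hyperelliptic curves with prescribed
$p$-torsion}, Manuscripta Math. 117 (2005), 299--317.
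\bibitem[HNR]{HNR} E. Howe, E. Nart, C. Ritzenthaler, {\em Jacobians in isogeny
classes of abelian surfaces over finite fields}, Ann. Inst. Fourier 59 (2009),
239--289.
\bibitem[Ho1]{Ho1} E. Howe, {\em Principally polarized ordinary abelian varieties
over finite fields}, Trans. Amer. Math. Soc. 347 (1995), 2361--2401.
\bibitem[Ho2]{Ho2} E. Howe, {\em Variations in the distribution of principally
polarized abelian varieties among isogeny classes}, arXiv:2005.14365.
\bibitem[HZ]{HZ} E. Howe, H. J. Zhu, {\em On the existence of absolutely simple
abelian varieties of a given dimension over an arbitrary field}, J. Number Theory
92 (2002), 139--163.
\bibitem[Ka]{Ka} I. K\'atai, {\em A remark on a theorem of H. Daboussi}, Acta
Math. Hungar. 47 (1986), 223--225.
\bibitem[KNRR]{KNRR} M. Kirschmer, F. Narbonne, C. Ritzenthaler, D. Robert,
{\em Spanning the isogeny class of a power of an elliptic curve},
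arXiv:2004.08315.
\bibitem[LR]{LR} G. Lachaud, R. Rolland, {\em On the number of points of
algebraic sets over finite fields}, J. Pure Appl. Algebra 219 (2015), 5117--5136.
\bibitem[LRZ]{LRZ} G. Lachaud, C. Ritzenthaler, A. Zykin, {\em Jacobians among
abelian threefolds: a formula of Klein and a question of Serre}, Math. Res. Lett.
17 (2010), 323--333.
\bibitem[No]{No} M. Nori, {\em Cycles on the generic abelian threefold}, Proc.
Indian Acad. Sci. Math. Sci. 99 (1989), 191--196.
\bibitem[NR]{NR} E. Nart, C. Ritzenthaler, {\em Jacobians in isogeny classes of
supersingular abelian threefolds in characteristic 2}, Finite Fields Appl. 14
(2008), 676--702.
\bibitem[OS]{OS} F. Oort, J. Steenbrink, {\em The local Torelli problem for
algebraic curves}, in: Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers 1979,
Sijthoff \& Noordhoff, 1980, 157--204.
\bibitem[OU]{OU} F. Oort, K. Ueno, {\em Principally polarized abelian varieties
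of dimension two or three are Jacobian varieties}, J. Fac. Sci. Univ. Tokyo Sect.
IA 20 (1973), 377--381.
\bibitem[Se]{Se} J.-P. Serre, appendix to K. Lauter, {\em Geometric methods for
improving the upper bounds on the number of rational points on algebraic curves
over finite fields}, J. Algebraic Geom. 10 (2001), 19--36.
\bibitem[VW]{VW} R. C. Vaughan, T. D. Wooley, {\em Further improvements in
Waring's problem}, Acta Math. 174 (1995), 147--240.
\bibitem[Wa]{Wa} W. Waterhouse, {\em Abelian varieties over finite fields}, Ann.
Sci. \'Ecole Norm. Sup. (4) 2 (1969), 521--560.
\end{thebibliography}

\end{document}
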